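\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[top=25mm,bottom=35mm,hmargin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}

\title{The Box-Ball System at critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Box-Ball System (BBS) is a soliton cellular automaton whose dynamics on the line is well understood at ball densities below $\frac12$. At density $\frac12$ the carrier typically has infinite load, and the evolution rule loses its meaning. We show that the model still has a canonical dynamics at this density, and that it runs in continuous time. On an explicit set of diffusive configurations, containing almost every sequence of fair coins, we construct a deterministic flow $\Phi_t$. It is the limit of the BBS with a large carrier, and also of the original automaton started from a block of length $L$ and observed at times of order $L^{1/3}$. For fair coins, it is furthermore the limit of the subcritical BBS as the density increases to $\frac12$. In this case every finite window evolves as an explicit Markov chain, and $k$-solitons have speed $k(k+1)(k+2)/3$. Finally, the flow has a universal scaling limit, which is a deterministic self-similar flow preserving two-sided Brownian motion without drift.
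\end{abstract}

\section*{Overview}

The Box-Ball System of Takahashi and Satsuma~\cite{TS} acts on configurations $\eta\in\{0,1\}^\Z$, where $\eta(x)=1$ means that box $x$ holds a ball. A step is performed by a carrier sweeping from left to right. It loads the balls that it meets and unloads one ball into each empty box, as far as its load permits. We write $T$ for the original map, whose carrier has unlimited capacity, and $T_\ell$ for the variant with capacity $\ell$~\cite{TM}. Here is an example with $\ell=2$. Stars mark the boxes where the carrier is blocked, being full or empty.
\[
\begin{array}{ll}
\texttt{0 1 1 1 0 1 0 0 0 1 1 0} & \eta\\
\texttt{0 1 2 2 1 2 1 0 0 1 2 1} & \text{load after the box}\\
\texttt{* . . * . . . . * . . .} & \text{blocked}\\
\texttt{0 0 0 1 1 0 1 1 0 0 0 1} & T_2\eta
\end{array}
\]

Ferrari, Nguyen, Rolla and Wang~\cite{FNRW} linearized $T$ on infinite configurations of density less than $\frac12$ by means of the \emph{slot decomposition}. They also constructed invariant measures and computed soliton speeds. Their work was followed by results on invariant measures~\cite{FG}, hydrodynamics~\cite{CS}, fluctuations~\cite{OSS} and continuous configurations~\cite{ABFG}. This theory relies on \emph{records}, the boxes where the unlimited carrier is blocked.

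At the critical density $\frac12$ records disappear. If the boxes are filled by fair coins, the load is infinite everywhere and $T$ is not defined. Croydon, Kato, Sasada and Tsujimoto~\cite{CKST} determined the configurations on which $T$ is defined and reversible. They showed that under an invariant law of density $\frac12$ the associated walk is bounded, and $T$ merely exchanges balls and empty boxes. They also let the density tend to $\frac12$ with a fixed number of steps, obtaining Pitman's transformation~\cite{Pitman} of Brownian motion with drift. Levine, Lyu and Pike~\cite{LLP} found the sizes of the solitons in a finite block of fair coins. As far as we know, no infinite-volume dynamics with unlimited capacity has been defined at this critical point.

We make three contributions. The first is the construction of such a dynamics. At density $\frac12$, a carrier of large capacity $\ell$ exchanges zeros and ones almost everywhere, and spares a given box about once in $\ell$ steps. These exceptional steps depend on the configuration at distances that grow with $\ell$. One could therefore expect a stochastic limit, driven by noise coming from infinity. We prove instead that the limit exists for each fixed configuration satisfying an explicit diffusivity condition. The result is a deterministic flow $(\Phi_t)_{t\in\R}$. The same flow arises if one keeps the unlimited carrier and cuts off the configuration instead. Neither statement involves a probability measure.

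The second contribution is the description of this flow. It conserves solitons, and we compute their asymptotic speeds. It preserves the law of fair coins, and under this law each finite window is a continuous-time Markov chain whose jumps are Pitman reflections. The apparent randomness of the jumps is entirely encoded in the initial configuration.

The third contribution is the scaling limit. Iterated two-sided reflections of a driftless Brownian path converge to a flow on Wiener space. This flow is the limit of the critical BBS for every finite-state hidden Markov initial law with density $\frac12$ and positive diffusivity. Large scales move faster than small ones: lengths of order $m^2$ evolve in times of order $1/m$.

The proofs start from a slot decomposition that uses no records. It is a variant of the linearizations in~\cite{FNRW,MSSS,Suda}, and we take from~\cite{MSSS,Suda} the description of slots through carriers and the idea of reading the configuration along its slots. The new ingredients are a comparison principle, which orders configurations having the same components, and a discrete Wronskian, which measures the time between them. We do not treat non-diffusive configurations of density $\frac12$, nor do we classify the invariant measures of the flow.

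The results are stated in \S\ref{sec:results}. In \S\ref{sec:slots} we introduce the decomposition and prove the comparison principle. In \S\ref{sec:clock} we study the Wronskian, and in \S\ref{sec:flow} we use it to construct the flow (Theorem~\ref{thm:flow}). Speeds are computed in \S\ref{sec:speeds} (Theorem~\ref{thm:speeds}). Invariant measures and fair coins are treated in \S\ref{sec:measures} (Theorems~\ref{thm:invariant} and~\ref{thm:coins}), and the Brownian limit in \S\ref{sec:brownian} (Theorem~\ref{thm:brownian}). Two postponed proofs are given in \S\ref{sec:postponed}.

\section{Preliminaries and results}
\label{sec:results}

For $\eta\in\{0,1\}^\Z$ write $\sigma=2\eta-1$. Let $\xi=\xi[\eta]$ be the walk with $\xi(0)=0$ and $\xi(x)-\xi(x-1)=\sigma(x)$. Denote by $\cY$ the set of configurations whose walk is unbounded on each of the two half-lines. A \emph{carrier} of capacity $\ell\ge0$ is a function $W:\Z\to\{0,\dots,\ell\}$ satisfying
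\begin{equation}
\label{eq:carrier}
W(x)=\min\{\ell,\max\{0,W(x-1)+\sigma(x)\}\}.
\end{equation}
Each $\eta\in\cY$ has exactly one, denoted $W_\ell$, and
\[
T_\ell\eta(x):=\eta(x)+W_\ell(x-1)-W_\ell(x)
\]
defines a bijection of $\cY$ (Lemma~\ref{lem:carrier}). If $\eta$ has finitely many balls, then $T\eta=T_\ell\eta$ as soon as $\ell$ is at least their number.

We call $x$ an \emph{$\ell$-slot} if the carrier is blocked at $x$, that is, if $W_\ell(x)=W_\ell(x-1)$. Below the critical density these are the slots of~\cite{FNRW}, see~\cite{MSSS,Suda}. It is convenient to work with
\[
U_\ell\eta:=1-T_\ell\eta,
\]
which flips the $\ell$-slots and leaves the other boxes unchanged. For even $n$ we have $U_\ell^n=T_\ell^n$.

\subsection{The critical flow}

Let $N_k(y)$ be the number of $k$-slots in $(0,y]$ if $y\ge0$, and minus their number in $(y,0]$ if $y<0$. We say that $\eta\in\cY$ is \emph{diffusive}, with diffusivity $D>0$, if there are $A<\infty$ and $\vep\in(0,1]$ such that
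\begin{equation}
\label{eq:diffusive}
|kN_k(y)-Dy|\le A\,k^{-\vep}\,(k^3+|y|)\qquad\text{for all }k\ge1,\ y\in\Z.
\end{equation}
Denote by $\cD$ the set of diffusive configurations. It is invariant under shifts, and its elements have density $\frac12$ because $|\xi(y)|\le k+|N_k(y)|$. The quantity $|N_k(y)|$ is essentially the variation of the walk truncated at height $k$, which for Brownian motion is close to $D|y|/k$, see~\cite{LM}.

By a \emph{critical hidden Markov chain} we mean a configuration $\eta(x)=\varphi(X_x)$, where $(X_x)_{x\in\Z}$ is a stationary irreducible Markov chain on a finite set, $\EE\eta(0)=\frac12$, and $D:=\lim_{y\to\infty}\EE\xi(y)^2/y$ is positive. Fair coins are the basic example, with $D=1$. The following is proved in \S\ref{sec:postponed}.

\begin{proposition}
\label{prop:hmm}
A critical hidden Markov chain is almost surely diffusive, with diffusivity $D$.
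\end{proposition}

We now state the main result.

\begin{theorem}
\label{thm:flow}
There are Borel maps $\Phi_t:\cD\to\cD$, $t\in\R$, and locally finite sets $J_x(\eta)\subset\R$, for $x\in\Z$ and $\eta\in\cD$, with the following properties.
\begin{enumerate}
\item[(a)] We have $\Phi_s\Phi_t=\Phi_{s+t}$. The maps preserve the diffusivity and commute with shifts. The function $t\mapsto\Phi_t\eta(x)$ is right-continuous, and locally constant outside $J_x(\eta)$. If $0\notin J_x(\eta)$, then $\Phi_0\eta(x)=\eta(x)$.
\item[(b)] Let $t\notin J_x(\eta)$. If $\ell\to\infty$ and $n/\ell\to t$, then
\[
U_\ell^n\eta(x)\longrightarrow\Phi_t\eta(x).
\]
\item[(c)] Let $t>0$ with $t\notin J_x(\eta)$. If $L\to\infty$, $n$ is even and $n^3/(3DL)\to t^2$, then
\[
T^n\big(\eta\one_{(-L,L]}\big)(x)\longrightarrow\Phi_t\eta(x).
\]
\end{enumerate}
\end{theorem}

So $\Phi$ is a group of bijections of $\Phi_0\cD$. The remaining configurations are those caught in the middle of a jump. Part (c) concerns the original automaton with finitely many balls. It says that the middle of a block of fair coins just alternates between $\eta$ and $1-\eta$ for $o(L^{1/3})$ steps, and moves according to $\Phi$ on the scale $L^{1/3}$.

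\subsection{Asymptotic speeds}

Number the $k$-slots by $\Z$ from left to right. Let $g$ be the number of $(k-1)$-slots strictly between the $k$-slots $i$ and $i+1$. We say that
\[
\zeta_k(i):=\lfloor g/2\rfloor
\]
solitons of size $k$ are \emph{appended} to slot $i$, and call $\zeta_k$ the $k$-th \emph{component}. The construction of $\Phi_t\eta$ in \S\ref{sec:flow} comes with a numbering of its slots for which the components do not depend on $t$. So solitons are conserved, and each one is tracked by the position $x_k^t(i)$ of the slot to which it is appended.

\begin{theorem}
\label{thm:speeds}
Let $\eta\in\cD$, and suppose that the slot densities $p_k=\lim_{|y|\to\infty}N_k(y)/y$ exist, with $p_0=1$. Then for all $k\ge1$ and $i\in\Z$,
\[
\lim_{t\to\infty}\frac{x_k^t(i)}{t}=v_k:=D\sum_{j=0}^{k-1}\frac{1}{p_jp_{j+1}}.
\]
For fair coins, $p_k=1/(k+1)$ and $v_k=k(k+1)(k+2)/3$.
\end{theorem}

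By the Ergodic Theorem this applies to every critical hidden Markov chain, whether or not its law is invariant in time. The relation with the speed equations of~\cite{FNRW} is explained in Remark~\ref{rmk:counterterm}.

\subsection{Invariant measures and fair coins}

\begin{theorem}
\label{thm:invariant}
Let $\mu$ be a probability measure on $\cD$ that is invariant under $T_\ell^2$ for infinitely many $\ell$. Then $\mu$ is invariant under $\Phi$, and $\mu(t\in J_x)=0$ for every $t$ and $x$.
\end{theorem}

This applies to fair coins, and to an infinite-dimensional family of laws described in Example~\ref{ex:family}.

For fair coins the dynamics can be written down. Let $\omega\in\{0,1\}^L$ be a word, with its walk started at $0$. For $j\ge1$, let $Q_j\omega$ be obtained by flipping the boxes at which the walk first reaches the heights $j,j+1,\dots$. Define $Q_{-j}\omega$ in the same way with the heights $-j,-j-1,\dots$. Set
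\begin{equation}
\label{eq:generator}
Gf(\omega):=\sum_{j\ne0}\big[f(Q_j\omega)-f(\omega)\big].
\end{equation}
The total jump rate at $\omega$ is the maximum of its walk minus the minimum.

\begin{theorem}
\label{thm:coins}
Let $\eta$ be a sequence of fair coins.
\begin{enumerate}
\item[(a)] The restriction of $(\Phi_t\eta)_{t\in\R}$ to any $L$ consecutive boxes is a stationary irreducible Markov chain with generator $G$.
\item[(b)] For $t\neq0$, the map $\Phi_t$ is isomorphic to a Bernoulli shift of infinite entropy.
\item[(c)] Let $\eta^\lambda$ be i.i.d.\ with density $\lambda<\frac12$, coupled with $\eta$ so that $\eta^\lambda(x)\to\eta(x)$ in probability for each $x$ as $\lambda\uparrow\frac12$. If $n\ge0$ is even and $(1-2\lambda)n\to t$, then $T^n\eta^\lambda(x)\to\Phi_t\eta(x)$ in probability.
\end{enumerate}
\end{theorem}

In particular, each box flips at the times of a Poisson process of rate one. Part (c) gives a third route to the same flow, and shows that the BBS slows down like $1-2\lambda$ near the critical point.

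\subsection{Scaling limit}

Let $\xi:\R\to\R$ be continuous, zero at the origin and unbounded on both half-lines. For real $\ell>0$, let $W_\ell$ be the Skorokhod reflection of $\xi$ in $[0,\ell]$, started from $-\infty$. Put
\[
U_\ell\xi:=2\big(W_\ell-W_\ell(0)\big)-\xi.
\]
For linearly interpolated walks and integer $\ell$ this agrees with the previous definition. For a path on $[0,h]$ define the Pitman reflections
\[
Q_a\xi(x):=\xi(x)-2\big(\max_{[0,x]}\xi-a\big)^+,\qquad
Q_{-a}\xi(x):=\xi(x)+2\big(-a-\min_{[0,x]}\xi\big)^+,\qquad a>0.
\]
Write $S_c\xi(x):=\xi(c^2x)/c$, and let $B$ be a standard two-sided Brownian motion.

\begin{theorem}
\label{thm:brownian}
There are maps $\Pi_t$, $t\in\R$, that preserve the law of $B$ and satisfy $\Pi_0=\mathrm{id}$ and $\Pi_s\Pi_t=\Pi_{s+t}$ almost surely, with the following properties.
\begin{enumerate}
\item[(a)] If $\ell\to\infty$ and $n/\ell\to t$, then $\PP\big(U_\ell^nB=\Pi_tB\text{ on }[-h,h]\big)\to1$ for every $h$.
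\item[(b)] For $c>0$ we have $\Pi_tS_c=S_c\Pi_{t/c}$ almost surely.
\item[(c)] The restriction of $(\Pi_tB)_t$ to $[0,h]$ has the finite-dimensional distributions of the Markov process that jumps from $\xi$ to $Q_a\xi$ at rate $\mathrm{d}a$, for $a\in[\min\xi,\max\xi]$.
\item[(d)] Let $\eta$ be a critical hidden Markov chain, and write $\xi^m[\eta](x):=\xi[\eta](m^2x/D)/m$. As $m\to\infty$, the finite-dimensional distributions of $\big(\xi^m[\Phi_{t/m}\eta]\big)_{t\in\R}$ converge to those of $(\Pi_tB)_{t\in\R}$, for the topology of locally uniform convergence.
\end{enumerate}
\end{theorem}

\section{Slot decomposition without records}
\label{sec:slots}

This section is deterministic and applies to all of $\cY$. We begin with elementary facts about carriers, proved in \S\ref{sec:postponed}.

\begin{lemma}
\label{lem:carrier}
\begin{enumerate}
\item[(a)] Two solutions of~\eqref{eq:carrier} on an interval coincide once the walk has made an increment of size $\ell$. Their numbers of blocked sites in any subinterval differ by at most $\ell$. Each $\eta\in\cY$ has exactly one carrier of each capacity.
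\item[(b)] A configuration is in $\cY$ if and only if, for every $\ell$, it has a carrier of capacity $\ell$ that is blocked infinitely often on both half-lines.
\item[(c)] The local rule $(W(x-1),\eta(x))\mapsto(W(x),T_\ell\eta(x))$ is an involution. The map $T_\ell$ is a bijection of $\cY$, inverted by a carrier moving from right to left, and it commutes with $\eta\mapsto1-\eta$.
\end{enumerate}
\end{lemma}

\subsection{Slots and components}

A \emph{labelling} of $\eta\in\cY$ is a family $N=(N_k)_{k\ge0}$ of functions $\Z\to\Z$ such that
\[
N_0(x)=x,\qquad N_k(x)-N_k(x-1)=\one\{x\text{ is a $k$-slot}\}.
\]
It is determined up to an additive constant for each $k\ge1$. The \emph{standard} labelling, used in~\eqref{eq:diffusive}, has $N_k(0)=0$. Let $x_k(i)$ be the $k$-slot at which $N_k=i$.

Since $W_1=\eta$, the site $x$ is a $1$-slot exactly when $\eta(x)=\eta(x-1)$. Define
\[
\Psi\eta(i):=\eta(x_1(i)),
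\]
which is the $1$-skip map of~\cite{Suda}. The walk of $\Psi\eta$ at $N_1(x)$ differs from $\xi(x)$ by a bounded amount, so $\Psi\eta\in\cY$. Denoting the objects attached to $\Psi\eta$ by a tilde, we have
\[
W_{k+1}(x)=\eta(x)+\widetilde W_k(N_1(x)).
\]
Indeed, the right-hand side solves~\eqref{eq:carrier} with capacity $k+1$. Outside the $1$-slots only its first term changes, by $\sigma(x)$, and at the $1$-slots only its second term can change.

It follows that the $(k+1)$-slots of $\eta$ are the $1$-slots whose label is a $k$-slot of $\Psi\eta$. Thus $N_{k+1}=\widetilde N_k\circ N_1$ for a labelling $\widetilde N$ of $\Psi\eta$. By induction, the slots are nested, and a $k$-slot is a $(k+1)$-slot exactly when it has the same value of $\eta$ as the previous $k$-slot.

The operators $\nabla f_k:=f_{k+1}-f_k$ and $\Delta f_k:=f_{k+1}-2f_k+f_{k-1}$ will always act on the index $k$, which we call the \emph{level}. For $k\ge1$ define
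\[
Z_k(i):=\Delta N_k(x_k(i)).
\]
Suppose there are $g$ slots of level $k-1$ strictly between $x_k(i)$ and $x_k(i+1)$. Each differs in value from the preceding $(k-1)$-slot. So $x_k(i+1)$ is a $(k+1)$-slot exactly when $g$ is even, and
\begin{equation}
\label{eq:Zzeta}
Z_k(i+1)-Z_k(i)=(g+1)-2+\one\{g\text{ even}\}=2\zeta_k(i).
\end{equation}
In particular $Z_k$ is non-decreasing. Note also that $\widetilde Z_k=Z_{k+1}$.

Given a second labelled configuration $(\eta',N')$, we mark its objects with a prime. The \emph{flux} from $(\eta,N)$ to $(\eta',N')$ is
\[
u_k(x):=N_k(x)-N'_k(x),\qquad\text{so that }u_0=0.
\]
It is the net number of labelled $k$-slots that have crossed from $(-\infty,x]$ to $(x,\infty)$.

\subsection{Evolution of components}

\begin{proposition}
\label{prop:linear}
For $\ell\ge1$, the map $U_\ell$ extends to a bijection of labelled configurations such that, for $n\in\Z$ and $(\eta',N')=U_\ell^n(\eta,N)$,
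\begin{align}
Z'_k&=Z_k+n\one\{k=\ell\},\label{eq:linear}\\
N'_{\ell+1}(x'_\ell(i))&=N_{\ell+1}(x_\ell(i)),\label{eq:top}\\
\sigma'(x)&=(-1)^{u_1(x)}\sigma(x).\label{eq:sign}
\end{align}
For $n=1$, we have $u_1(x)=\one\{x\text{ is an $\ell$-slot of }\eta\}$.
\end{proposition}

\begin{proof}
The configurations $T_\ell\eta$ and $U_\ell\eta$ have the same slots. We construct a labelling $N'$ of $T_\ell\eta$ satisfying~\eqref{eq:linear} and~\eqref{eq:top} with $n=1$, by induction on $\ell$. For $\ell=0$ the map $T_0$ is the identity, and we take $N'=N$.

Let $\ell\ge1$, and let $b$ be the indicator of the $\ell$-slots. Write $\eta''=T_\ell\eta$. If $b(x)=1$, then $\eta(x)=\eta(x-1)$. If $b(x-1)=1$ and $b(x)=0$, then $\eta(x)\ne\eta(x-1)$. Since $T_\ell$ flips exactly the sites where $b=0$,
\[
\one\{\eta''(x)=\eta''(x-1)\}=\one\{\eta(x)=\eta(x-1)\}-b(x)+b(x-1).
\]
So we can set $N'_1:=N_1-b$, and then $x'_1(i)=x_1(i)+b(x_1(i))$. Whether or not this slot has moved, $\eta''(x'_1(i))=\eta''(x_1(i))$, because $x'_1(i)$ is a $1$-slot of $\eta''$. The site $x_1(i)$ is an $\ell$-slot of $\eta$ exactly when $i$ is an $(\ell-1)$-slot of $\Psi\eta$. Therefore
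\begin{equation}
\label{eq:intertwine}
\Psi T_\ell\eta=T_{\ell-1}\Psi\eta.
\end{equation}

Let $\widetilde N'$ be the labelling of the right-hand side given by the induction hypothesis, and set $N'_{k+1}:=\widetilde N'_k\circ N'_1$. This gives~\eqref{eq:top}, and~\eqref{eq:linear} for $k\ge2$. At level $1$ we have $Z_1(i)=x_1(i)-2i+\widetilde N_1(i)$, so
\[
Z'_1(i)-Z_1(i)=b(x_1(i))-\big(\widetilde N_1(i)-\widetilde N'_1(i)\big).
\]
For $\ell=1$ this is $1-0$. For $\ell\ge2$ the two terms cancel, by the induction hypothesis.

Identity~\eqref{eq:sign} for $n=1$ is the definition of $U_\ell$. All the identities are preserved when the same constants are added to $N$ and $N'$. We may thus take the extension to commute with such additions, which makes it a bijection. The case of general $n$ follows by iteration.
\end{proof}

\subsection{A comparison principle}

By the next lemma, $k\mapsto N_k(x)$ nearly solves the equation $\Delta N_k=Z_k(N_k)$. What matters is that the error is one unit over a whole interval of levels, and does not accumulate.

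\begin{lemma}
\label{lem:compare}
Let $I$ be a finite interval of positive integers.
\begin{enumerate}
\item[(a)] For every $x$,
\[
\sum_{k\in I}Z_k(N_k(x))\le\sum_{k\in I}\Delta N_k(x)\le1+\sum_{k\in I}Z_k(N_k(x)+1).
\]
\item[(b)] Suppose that $Z'_k=Z_k+n_k$ for $k\in I$, with constants $n_k$. If $N'_k(x')<N_k(x)$ for all $k\in I$, then
\[
\sum_{k\in I}\big(\Delta N'_k(x')-n_k\big)\le1+\sum_{k\in I}\Delta N_k(x).
\]
If $N'_k(x')>N_k(x)$ for all $k\in I$, the opposite inequality holds with $-1$ in place of $1$.
\item[(c)] If $Z'_k=Z_k$ for $1\le k<K$, then $u_0(x),\dots,u_K(x)$ is monotone. When it is non-decreasing, $\nabla u_q(x)\ge\nabla u_p(x)-1$ for $p\le q<K$.
\item[(d)] For $x\le y$, the sequence $f_k=N_k(y)-N_k(x)$ satisfies $\nabla f_q\ge\nabla f_p-1$ for $p\le q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $i=N_k(x)$. From $x_k(i)$ to $x$, the functions $N_k$ and $N_{k+1}$ are constant and $N_{k-1}$ does not decrease. This gives the first inequality.

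Let $e_k$ be the indicator that the first $k$-slot strictly to the right of $x$ is a $(k+1)$-slot. From $x$ to $x_k(i+1)$, the functions $N_k$ and $N_{k+1}$ increase by $1$ and $e_k$ respectively, while $N_{k-1}$ increases by at least $2-e_{k-1}$. Hence
\[
Z_k(i+1)-\Delta N_k(x)\ge e_k-e_{k-1}.
\]
The sum of the right-hand side over $I$ is at least $-1$.

(b) Apply (a) to both configurations, and use that $Z_k$ is non-decreasing.

(c) Let $a$ be the first level at which the flux is non-zero. By symmetry we may assume $u_a\ge1$. If $u_k\ge1$ for $a\le k\le b<K$, then (b) gives $\nabla u_b\ge\nabla u_{a-1}-1=u_a-1\ge0$. Monotonicity follows by induction on $b$. For the second claim, write $\nabla u_q-\nabla u_p$ as a sum of terms $\Delta u_k$. Those with $u_k=0$ are non-negative. The others correspond to an interval of levels, to which (b) applies.

(d) The sequence $f$ is non-negative and non-increasing, so the last argument applies again.
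\end{proof}

\section{The clock}
\label{sec:clock}

In a diffusive configuration, $Z_k(i)$ behaves on average like $2i/k^2$. So a flux that preserves $Z$ should nearly solve $\Delta u_k=2u_k/k^2$, an equation whose solutions behave like combinations of $1/k$ and $k^2$. Time will be three times the coefficient of $k^2$. To extract it we use a Wronskian.

Let $w_k:=1/(k+1)$. For a sequence $u$ with $u_0=0$, define
\begin{equation}
\label{eq:tau}
\tau_k:=w_ku_{k+1}-w_{k+1}u_k=\frac{\nabla u_k}{k+2}+\frac{u_{k+1}}{(k+1)(k+2)}.
\end{equation}
We write $\tau_k(x)$ when $u$ is the flux at $x$. Direct computation gives
\begin{equation}
\label{eq:tauid}
\tau_k-\tau_{k-1}=w_k\Delta u_k-u_k\Delta w_k,\qquad
\frac{u_k}{w_k}=\sum_{j=0}^{k-1}(j+1)(j+2)\tau_j.
\end{equation}
If $u_0,\dots,u_{k+1}$ is monotone, then $\tau_k$ has the sign of $u_{k+1}$, and
\begin{equation}
\label{eq:taubound}
|u_k|\le|u_{k+1}|\le(k+1)(k+2)|\tau_k|.
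\end{equation}

\subsection{One dyadic range of levels}

The idea is to compare $N'_k(0)$ with $N_k(y)$, for sites $y$ chosen so that the two are close.

\begin{lemma}
\label{lem:octave}
For each $D>0$ there are $\theta_0>0$ and $C<\infty$ with the following property. Let $(\eta,N)$ and $(\eta',N')$ be labelled configurations, with $N$ standard, and let $u=u(0)$. Let $a\le b\le2a$ be positive integers. Suppose that $u_0,\dots,u_b$ is monotone and that $Z'_k=Z_k+n_k$ for $a\le k\le b$. Let $0<\theta\le\theta_0$ and $Y$ satisfy $\theta^2a\ge1$ and $\theta^2Y\ge a^2$, and put $R:=Y+a|u_b|$. Assume that
\begin{equation}
\label{eq:H}
|N_k(y)-Dw_ky|\le\theta^4\,\frac{Y+|y|}{a}\qquad\text{for }a/2\le k\le4a,
\end{equation}
whenever $|y|\le|u_b|/(Dw_b)+\theta R$. Then
\[
\Big|\tau_b-\tau_{a-1}+\sum_{k=a}^bn_kw_k\Big|\le C\,\frac{\theta R}{a^3}.
\]
\end{lemma}

\begin{proof}
We first show that, at any $y$ where~\eqref{eq:H} holds,
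\begin{equation}
\label{eq:derivative}
|\nabla N_k(y)-Dy\nabla w_k|\le C\theta^2\,\frac{Y+|y|}{a^2}\qquad\text{for }a-1\le k\le2a.
\end{equation}
Let $r=\lfloor\theta^2a\rfloor\ge1$. For $y\ge0$, Lemma~\ref{lem:compare}(d) gives
\[
\frac{N_k(y)-N_{k-r}(y)}{r}-1\le\nabla N_k(y)\le\frac{N_{k+r}(y)-N_k(y)}{r}+1.
\]
For $y<0$ the same holds with $-N$ in place of $N$. Now insert~\eqref{eq:H}. The corresponding difference quotients of $w$ are $\nabla w_k+O(r/a^3)$, and $1\le\theta^2Y/a^2$. This proves~\eqref{eq:derivative}.

Set $y_k:=-u_k/(Dw_k)$. This sequence is monotone on $[a,b]$, and $|y_k|\le|y_b|\le CR$. Take an interval $I=[p,q]\subset[a,b]$, and let
\[
y^-:=\big\lfloor\min_Iy_k-C_1\theta^4R\big\rfloor,\qquad y^+:=\big\lceil\max_Iy_k+C_1\theta^4R\big\rceil.
\]
Note that $\theta^4R\ge1$. Choosing $C_1$ large and then $\theta_0$ small, we get that~\eqref{eq:H} holds at $y^\pm$ and that
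\[
N_k(y^-)<-u_k=N'_k(0)<N_k(y^+)\qquad\text{for }k\in I.
\]
By Lemma~\ref{lem:compare}(b), the sum $\sum_I(-\Delta u_k-n_k)$ lies between $\sum_I\Delta N_k(y^-)-1$ and $\sum_I\Delta N_k(y^+)+1$. These sums telescope, so~\eqref{eq:derivative} gives
\[
\sum_{k\in I}\Delta N_k(y^\pm)=Dy^\pm\sum_{k\in I}\Delta w_k+O(\theta^2R/a^2).
\]
Put $d_k:=\Delta u_k+n_k+Dy_k\Delta w_k$. Since $\Delta w_k=O(a^{-3})$, we conclude that
\[
\Big|\sum_{k\in I}d_k\Big|\le C\,\frac{|I|\,|y_q-y_p|}{a^3}+C\,\frac{\theta^2R}{a^2}.
\]

Any interval $[a,c]\subset[a,b]$ can be split into $O(1/\theta)$ intervals of at most $\theta a$ points each. The corresponding quantities $|y_q-y_p|$ add up to at most $CR$. Hence $|\sum_{k=a}^cd_k|\le C\theta R/a^2$, and summation by parts gives $|\sum_{k=a}^bw_kd_k|\le C\theta R/a^3$. By~\eqref{eq:tauid}, this last sum is the expression in the statement.
\end{proof}

\subsection{The Wronskian is nearly constant}

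For later use in the scaling limit we include a parameter $m\ge1$. Consider the following condition on the standard labelling:
\begin{equation}
\label{eq:scaled}
|kN_k(y)-Dy|\le A\,(m/k)^{\vep}\,\big(k^3/m+|y|\big)\qquad\text{for all }k\ge m,\ y\in\Z.
\end{equation}
For $m=1$ this is~\eqref{eq:diffusive}. Write $\beta:=\vep/4$.

\begin{proposition}
\label{prop:clock}
Suppose that $\eta$ satisfies~\eqref{eq:scaled}. There is $C$, depending only on $D$, $A$ and $\vep$, such that for all $x\in\Z$ and $k\ge Cm$ the following hold.
\begin{enumerate}
\item[(a)] If $k\le K$ and $Z'_j=Z_j$ for $1\le j\le K$, then
\[
|\tau_k(x)-\tau_K(x)|\le C\Big(\frac mk\Big)^\beta\Big(\frac1m+\frac{|x|}{k^3}+|\tau_K(x)|\Big).
\]
\item[(b)] If $k<\ell$ and $(\eta',N')=U_\ell^n(\eta,N)$, the same bound holds with $\tau_K(x)$ replaced by $n/\ell$ on both sides.
\end{enumerate}
\end{proposition}

\begin{proof}
Move $x$ to the origin, and add the same constants to both labellings so that $N$ becomes standard. The flux is unchanged. By~\eqref{eq:scaled}, the bound~\eqref{eq:H} holds for all $y$, with
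\[
Y=a^3/m+|x|,\qquad\theta=C_2(m/a)^\beta,
\]
where $C_2\ge1$ is a constant. For $a\ge Cm$, the conditions of Lemma~\ref{lem:octave} on $\theta$ and $Y$ are satisfied.

(a) The flux is monotone up to level $K+1$ by Lemma~\ref{lem:compare}(c). Put $h=1/m+|x|/k^3$. Lemma~\ref{lem:octave} and~\eqref{eq:taubound} give
\[
|\tau_b-\tau_{a-1}|\le C(m/a)^\beta\big(h+|\tau_b|\big)\qquad\text{for }k<a\le b\le\min\{2a,K\}.
\]
Split $(k,K]$ into such intervals, with geometrically increasing left endpoints $a$. The factors $(m/a)^\beta$ add up to at most $C(m/k)^\beta$. Going down from $K$, we first see that $h+|\tau|$ is at most $C(h+|\tau_K|)$ at all the endpoints. Summing the displayed bounds then gives the claim.

(b) By~\eqref{eq:linear}, the flux is monotone up to level $\ell$. Lemma~\ref{lem:octave} with $a=b=\ell$ gives
\[
|\tau_\ell-\tau_{\ell-1}+nw_\ell|\le C\theta R/\ell^3.
\]
By~\eqref{eq:top}, the site $y=x_\ell(-u_\ell)$ satisfies $N_\ell(y)=-u_\ell$ and $N_{\ell+1}(y)=-u_{\ell+1}$. From~\eqref{eq:H} we get $|y|\le CR$. Using~\eqref{eq:H} and~\eqref{eq:derivative},
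\[
\tau_\ell=N_\ell(y)\nabla w_\ell-w_\ell\nabla N_\ell(y)=O(\theta^2R/\ell^3).
\]
Since $R/\ell^3\le C(1/m+|x|/\ell^3+|\tau_{\ell-1}|)$ by~\eqref{eq:taubound}, and $\theta$ is small, it follows that
\[
|\tau_{\ell-1}-n/\ell|\le C(m/\ell)^\beta\big(1/m+|x|/\ell^3+|n|/\ell\big).
\]
Combine this with (a) for $K=\ell-1$.
\end{proof}

\section{Construction of the flow}
\label{sec:flow}

Here we prove Theorem~\ref{thm:flow}. Throughout the section, $\eta\in\cD$ is fixed and $N$ is its standard labelling. Constants may depend on $\eta$.

\subsection{Companions}

We call $(\eta',N')$ a \emph{companion} of $(\eta,N)$ if $Z'_k=Z_k$ for all $k\ge1$ and~\eqref{eq:sign} holds at every site. This defines an equivalence relation on labelled configurations. By~\eqref{eq:Zzeta}, companions have the same components.

\begin{lemma}
\label{lem:lag}
For each companion there is $t\in\R$, called its \emph{lag}, such that for all $x$ and all $k\ge C$,
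\begin{align}
|\tau_k(x)-t|&\le Ck^{-\beta}\big(1+|t|+|x|/k^3\big),\label{eq:lagtau}\\
|u_k(x)-tk^2/3|&\le Ck^{-\beta/2}\big((1+|t|)k^2+|x|/k\big).\label{eq:lagu}
\end{align}
The constant $C$ does not depend on the companion. Companions are diffusive with diffusivity $D$, and lags add under composition. If $t>0$, then $u_k(x)\ge0$ for all $k$ and $x$.
\end{lemma}

\begin{proof}
Use Proposition~\ref{prop:clock}(a) with $m=1$. Fixing a large $k$ shows that $\tau_K(x)$ is bounded in $K$, and the same estimate then shows that it converges. The limit $t$ does not depend on $x$, because $|u_k(x)-u_k(0)|\le|x|$. Letting $K\to\infty$ gives~\eqref{eq:lagtau}.

For~\eqref{eq:lagu}, split the sum in~\eqref{eq:tauid} at $j_0=\lceil\sqrt k\,\rceil$. The terms below $j_0$ add up to $u_{j_0}/w_{j_0}$. By~\eqref{eq:taubound} and~\eqref{eq:lagtau}, this is $O\big((1+|t|)j_0^3+|x|j_0^{-\beta}\big)$. By~\eqref{eq:lagtau}, the other terms add up to $tk^3/3+O\big((1+|t|)k^{3-\beta}+|x|j_0^{-\beta}\big)$.

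The standard labelling of $\eta'$ is $N_k(y)-u_k(y)+u_k(0)$. So~\eqref{eq:lagu} gives~\eqref{eq:diffusive} for $\eta'$ and large $k$, with exponent $\beta/2$. For bounded $k$ that condition is trivial. Lags add because $\tau$ is linear in $u$. The last claim follows from~\eqref{eq:lagu} and the monotonicity of the flux.
\end{proof}

\begin{lemma}
\label{lem:compact}
Let $(\eta^j,N^j)$ be labelled configurations, and let $u^j=N-N^j$, with Wronskians $\tau^j$. Suppose that $Z^j_k\to Z_k$ pointwise for each $k$, and that~\eqref{eq:sign} holds at each site for large $j$. Suppose also that $u^j_k(0)$ is bounded in $j$ for each $k$, and that
\[
\lim_{k\to\infty}\limsup_{j\to\infty}|\tau^j_k(0)-t|=0.
\]
Then every subsequence has a further subsequence that converges pointwise to a companion with lag $t$.
\end{lemma}

\begin{proof}
We claim that each position $x^j_k(i)$ is bounded in $j$. This is clear for $k=0$. By~\eqref{eq:Zzeta}, at most $Z^j_k(i+1)-Z^j_k(i)+1$ slots of level $k-1$ lie strictly between the $k$-slots $i$ and $i+1$. Since $N^j_k(0)$ and $N^j_{k-1}(0)$ are bounded, so is the label of $x^j_k(i)$ as a $(k-1)$-slot. The claim follows by induction on $k$.

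Pass to a subsequence along which the configurations, carriers, labellings and slot positions all converge pointwise. The limiting carriers solve~\eqref{eq:carrier} for the limit $\eta'$, and they are blocked infinitely often on both half-lines. By Lemma~\ref{lem:carrier}, $\eta'\in\cY$ and the limit $N'$ is a labelling of $\eta'$. The identities $Z'=Z$ and~\eqref{eq:sign} pass to the limit, and the last hypothesis identifies the lag.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}(a) and (b)]
Let $\ell\to\infty$ and $n/\ell\to t$. By Propositions~\ref{prop:linear} and~\ref{prop:clock}(b), together with~\eqref{eq:taubound}, Lemma~\ref{lem:compact} applies to $U^n_\ell(\eta,N)$. So there are companions of every lag.

By Lemma~\ref{lem:lag}, a companion with a larger lag has a larger or equal flux at every site and level. Take companions with lags strictly decreasing to $t$. Their fluxes decrease, and Lemma~\ref{lem:compact} applies by~\eqref{eq:lagtau}. Their limit is therefore a companion with lag $t$, whose flux is maximal among those with lag $t$. We define $\Phi_t\eta$, with its labelling $N^t$, to be this maximal companion. Lags increasing to $t$ give in the same way a minimal one.

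Let $f_x^+(t)$ and $f_x^-(t)$ be the values of $u_1(x)$ for the maximal and the minimal companion. Then $f^+_x$ is integer-valued, non-decreasing and right-continuous, and its left limit at $t$ is $f^-_x(t)$. So
\[
J_x(\eta):=\{t:f_x^-(t)<f_x^+(t)\}
\]
is locally finite. By~\eqref{eq:sign}, $\Phi_t\eta(x)$ is determined by $\eta(x)$ and $f^+_x(t)$, which gives its regularity in $t$.

If $t\notin J_x(\eta)$, all companions with lag $t$ have the same value of $u_1(x)$, and hence agree at $x$. This proves (b). It also proves the claim about $\Phi_0$, since $\eta$ is its own companion with lag $0$.

The companions of $(\Phi_t\eta,N^t)$ with lag $s$ are those of $(\eta,N)$ with lag $s+t$. Maximality is not affected by a change of labelling. Hence $\Phi_s\Phi_t=\Phi_{s+t}$, and
\begin{equation}
\label{eq:Jshift}
J_x(\Phi_t\eta)=J_x(\eta)-t.
\end{equation}
Finally, $\Phi_t\eta(x)=\lim_{s\downarrow t}\limsup_{\ell}U_\ell^{\lfloor s\ell\rfloor}\eta(x)$, and $f^+_x(t)$ is given by the same formula with fluxes. This shows measurability and commutation with shifts.
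\end{proof}

\subsection{Finitely many balls}

With a finite block, the largest solitons escape first. We will see that after $n$ steps this acts as a carrier of effective capacity $K\approx\sqrt{3DL/n}$.

\begin{proof}[Proof of Theorem~\ref{thm:flow}(c)]
Let $\eta^L=\eta\one_{(-L,L]}$, with standard labelling $N^L$ and associated functions $Z^L_k$. By Lemma~\ref{lem:carrier}(a), $N^L\to N$ and $Z^L\to Z$ pointwise, and
\[
|N^L_k(y)-N_k(y)|\le k\qquad\text{for }|y|\le L.
\]
So $N^L$ satisfies~\eqref{eq:diffusive} for $|y|\le L$, with $A+1$ in place of $A$.

Take $\ell=2L+1$, so that $T^n\eta^L=U^n_\ell\eta^L$. Let $N'$ be its labelling from Proposition~\ref{prop:linear}, and put $u_k=-N'_k(0)$. By Lemma~\ref{lem:compact} and the definition of $J_x$, it suffices to prove that each $u_k$ is bounded in $L$ and that
\begin{equation}
\label{eq:goal}
\lim_{k\to\infty}\limsup_{L\to\infty}|\tau_k-t|=0.
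\end{equation}
Write $H=L^{1/3}$, so that $n$ is of order $H$.

\emph{High levels.} There are at most $2L$ balls, so the $k$-slots are the same for all $k\ge\ell-1$, both before and after the evolution. For these levels $\nabla N^L_k\equiv0$, and $\nabla N'_k$ is constant in space. Then~\eqref{eq:top} gives $\nabla N'_\ell=0$, and~\eqref{eq:linear} gives $\nabla u_{\ell-1}=n$. By Lemma~\ref{lem:compare}(c), $u$ is non-decreasing up to level $\ell$, and $\nabla u_k\le n+1$ for $k<\ell$.

Let $q_k:=-N^L_k(-L)$, which is non-increasing in $k$. Uniformly for $k/H$ in compact subsets of $(0,\infty)$, the bounds~\eqref{eq:diffusive} and~\eqref{eq:derivative} give
\[
q_k=(1+o(1))\,DL/k,\qquad|\nabla q_k|=(1+o(1))\,DL/k^2.
\]
All sites $y\le-L$ are slots of $\eta^L$ at every level, so $\Delta N^L_k(y)=-\Delta q_k$ at such sites. Apply Lemma~\ref{lem:compare}(b) on the levels $(a,\ell-1]$, first with a very negative $y$ and then with $y=-L$. We get
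\begin{equation}
\label{eq:tail}
n-\nabla u_a\le|\nabla q_a|+1,\qquad\text{and}\qquad n-\nabla u_a\ge|\nabla q_a|-1\quad\text{if }u_a>q_a.
\end{equation}

\emph{The effective capacity.} Let $K$ be the first level with $u_K>q_K$. Since $u_k\le(n+1)k$, we have $K\ge cH$. For a large constant $C_3$, the first bound in~\eqref{eq:tail} gives $\nabla u_k\ge n/2$ on $[C_3H,2C_3H]$, and hence $K\le2C_3H+1$. So $K$ is of order $H$, and
\[
u_K=(1+o(1))\,DL/K,\qquad\nabla u_K=n-(1+o(1))\,DL/K^2.
\]
Inserting these in~\eqref{eq:tau} gives $\tau_K=n/K+o(1)$.

Fix a small $\delta>0$ and let $K_\delta=\lfloor(1-\delta)K\rfloor$. Then $u_{K_\delta}=u_K+O(\delta H^2)$. By~\eqref{eq:tail} and Lemma~\ref{lem:compare}(c), also $\nabla u_{K_\delta}=\nabla u_K+O(\delta H)+o(H)$. Therefore
\begin{equation}
\label{eq:Kdelta}
\tau_{K_\delta}=n/K+O(\delta)+o(1),\qquad u_{K_\delta}/w_{K_\delta}=(1+O(\delta)+o(1))\,DL.
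\end{equation}

\emph{Low levels.} For $b\le K_\delta$ we have $u_b/(Dw_b)\le(1-\delta+o(1))L$. Consider Lemma~\ref{lem:octave} with $Y=a^3$ and $\theta=C_2a^{-\beta}$, for $a\le b\le K_\delta$. Here $R\le CL$. So, for $a\ge k_0(\delta)$ and large $L$, the lemma requires~\eqref{eq:H} only for $|y|\le L$, where it holds. The proof of Proposition~\ref{prop:clock}(a) then gives
\[
|\tau_k-\tau_{K_\delta}|\le Ck^{-\beta}\qquad\text{for }k_0(\delta)\le k\le K_\delta.
\]
In particular each $u_k$ is bounded in $L$, by~\eqref{eq:taubound}.

From~\eqref{eq:tauid} we now get $u_{K_\delta}/w_{K_\delta}=(\tau_{K_\delta}+o(1))K_\delta^3/3$. Comparing with~\eqref{eq:Kdelta} and letting $\delta\to0$, we find $nK^2/(3DL)\to1$. Hence $(n/K)^2=n^3/(nK^2)\to t^2$. Together with~\eqref{eq:Kdelta} and the last display, this proves~\eqref{eq:goal}.
\end{proof}

\section{Asymptotic speed of solitons}
\label{sec:speeds}

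\begin{proof}[Proof of Theorem~\ref{thm:speeds}]
By~\eqref{eq:diffusive} we have $kp_k\to D$. Since $p_k$ is non-increasing, it is positive for all $k$. From the definition of $Z_k$,
\[
Z_k(i)=i\,\Delta p_k/p_k+o(|i|)\qquad\text{as }|i|\to\infty.
\]
Fix $c\in\R$ and let $x=\lfloor ct\rfloor$. By~\eqref{eq:lagu} and the monotonicity of the flux, each ratio $N^t_k(x)/t$ is bounded as $t\to\infty$. Let $(\nu_k)_{k\ge0}$ be a subsequential limit of these ratios, so that $\nu_0=c$.

Lemma~\ref{lem:compare}(a), applied to $\Phi_t\eta$ at a single level, gives $p_k\Delta\nu_k=\nu_k\Delta p_k$. So $p_{k+1}\nu_k-p_k\nu_{k+1}$ is a constant $\kappa$, and
\[
\nu_k=p_k(c-\kappa V_k),\qquad V_k:=\sum_{j=0}^{k-1}\frac1{p_jp_{j+1}}.
\]
Along the subsequence, $u_k(x)/t$ therefore tends to $\kappa p_kV_k$. By~\eqref{eq:lagu}, this limit is asymptotic to $k^2/3$ as $k\to\infty$. On the other hand, $p_kV_k\sim k^2/(3D)$. Hence $\kappa=D$, and
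\[
N^t_k(\lfloor ct\rfloor)/t\longrightarrow p_k(c-v_k).
\]
So the slot with a fixed label is eventually to the left of $ct$ if $c>v_k$, and to its right if $c<v_k$.

For fair coins, the uniform law on $\{0,\dots,k\}$ is the unique stationary law of the load. A site is thus a $k$-slot with probability $1/(k+1)$, and $v_k=\sum_{j<k}(j+1)(j+2)=k(k+1)(k+2)/3$.
\end{proof}

\begin{remark}
\label{rmk:counterterm}
The density of $j$-solitons is $\rho_j=\frac12\Delta p_j$, by~\eqref{eq:Zzeta}. The subcritical speed equations of~\cite{FNRW} can be written as
\[
p_kv_k=k-\sum_{j\ge1}2(k\wedge j)\rho_jv_j.
\]
At the critical density, $s_k:=p_kv_k$ satisfies $\Delta s_j=2\rho_jv_j$ and $s_0=0$. Hence, for every $M\ge k$,
\[
p_kv_k=k\,\nabla s_M-\sum_{j\le M}2(k\wedge j)\rho_jv_j.
\]
Since $s$ is convex and $s_M\sim M^2/3$, we have $\nabla s_M\to\infty$. So the free speed $k$ is multiplied by a divergent factor, which compensates the divergent delay caused by large solitons. For fair coins $\rho_jv_j=\frac13$, so that solitons of every size cross the origin at the same rate.
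\end{remark}

\section{Invariant measures}
\label{sec:measures}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
The sets $J_x$ are countable. By Fubini's theorem, for almost every $t$ we have $\mu(t\in J_x)=0$ for all $x$. For such $t$, Theorem~\ref{thm:flow}(b) shows that $\Phi_t$ is a $\mu$-a.s.\ limit of even powers of maps $T_\ell$, with $\ell$ as in the hypothesis. So $\Phi_t$ preserves $\mu$. By right-continuity this holds for all $t$. Then $\mu(t\in J_x)$ does not depend on $t$ by~\eqref{eq:Jshift}, and hence it vanishes.
\end{proof}

\subsection{Fair coins}

We need a Burke-type property, familiar for the BBS from~\cite{HMO,CKST}.

\begin{lemma}
\label{lem:burke}
Let $\eta$ be a sequence of fair coins. Then so are $T_\ell\eta$ and $U_\ell\eta$. The loads at the origin for $\eta,U_\ell\eta,U_\ell^2\eta,\dots$ are i.i.d.\ uniform on $\{0,\dots,\ell\}$, and independent of $(\eta(x))_{x>0}$.
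\end{lemma}

\begin{proof}
The load $W_\ell(-M)$ is uniform and depends only on the boxes $x\le-M$. By Lemma~\ref{lem:carrier}(c), there is a bijection taking $W_\ell(-M)$ and the restriction of $\eta$ to $(-M,0]$ to $W_\ell(0)$ and the restriction of $U_\ell\eta$ to $(-M,0]$. Letting $M\to\infty$, we see that $(U_\ell\eta(x))_{x\le0}$ is a sequence of fair coins independent of $W_\ell(0)$. The later loads at the origin are functions of this sequence, so the loads are i.i.d.\ by induction. All of them are functions of $(\eta(x))_{x\le0}$. Invariance on the whole line follows by shifting.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coins}]
(a) Consider the window $\{1,\dots,L\}$, and let $\ell>2L$. Suppose the carrier enters with load $a$. Then $U_\ell$ acts on the window as $Q_{-a-1}$ if $a<L$, as $Q_{\ell-a+1}$ if $a>\ell-L$, and as the identity otherwise. By Lemma~\ref{lem:burke}, the window is a Markov chain under $U_\ell$, with transition matrix $I+G/(\ell+1)$.

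By Proposition~\ref{prop:hmm}, Lemma~\ref{lem:burke} and Theorem~\ref{thm:invariant}, the flow preserves the law of $\eta$ and has no fixed jump times. Theorem~\ref{thm:flow}(b) then shows that under $\Phi$ the window is a stationary Markov chain with semigroup $e^{tG}$.

If a word is not constant, one of $Q_1$ and $Q_{-1}$ makes its first run longer. These two maps also connect the two constant words. So the word $1\cdots1$ can be reached from every state. Since the stationary law is uniform, all states are recurrent, and the chain is irreducible.

(b) Observed at the multiples of $t$, the window $[-L,L]$ is a mixing finite Markov chain. It is therefore isomorphic to a Bernoulli shift~\cite{FO}. These factors increase to the full $\sigma$-field as $L\to\infty$, and an increasing limit of Bernoulli factors is Bernoulli~\cite{Ornstein}.

For every $j\ge1$, the entropy of $\Phi_t$ is $j$ times that of $\Phi_{t/j}$. Looking at a single box, it is thus at least $j$ times the entropy of a coin with parameter $\frac12(1-e^{-2|t|/j})$. This lower bound tends to infinity with $j$.

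(c) Let $r=\lambda/(1-\lambda)$. The local rule of $T$ is an involution that conserves the sum of the load and the content of the box. So it preserves the product of the geometric law $(1-r)r^a$ with the Bernoulli law of parameter $\lambda$. As in Lemma~\ref{lem:burke}, the successive loads at the origin are then i.i.d.\ geometric and independent of the initial configuration to its right. This fact is from~\cite{CKST}.

With incoming load $a$, the map $T$ acts on the window as $Q_{-a-1}$ followed by the exchange of zeros and ones. This exchange conjugates $Q_{-j}$ to $Q_j$. So the two-step transition matrix is $I+(1-r)G+O((1-r)^2)$. Since $1-r\sim2(1-2\lambda)$, the pair $(\eta^\lambda,T^n\eta^\lambda)$ converges in law to $(\eta,\Phi_t\eta)$. Hence so does $(\eta,T^n\eta^\lambda)$.

Finally, $\Phi_t\eta(x)$ can be approximated in probability by functions of finitely many coordinates of $\eta$. This upgrades the convergence in law to convergence in probability.
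\end{proof}

\subsection{Other invariant measures}

\begin{example}
\label{ex:family}
Let $\tilde\eta$ be a critical hidden Markov chain whose law is invariant under every $T_\ell$. Let $\zeta$ be an independent i.i.d.\ sequence of bounded non-negative integers. There is a unique configuration with a $1$-slot labelled $0$ at the origin such that $\Psi\eta=\tilde\eta$ and $\zeta_1=\zeta$. After the letter $\tilde\eta(i)$ one writes $2\zeta(i)+\one\{\tilde\eta(i)\ne\tilde\eta(i+1)\}$ letters, each different from its predecessor. Repeating the last letter written then gives $\tilde\eta(i+1)$.

Let $\eta$ be the stationary version of this configuration. It is again a critical hidden Markov chain, whose hidden state records the current transition of the old chain, the value $\zeta(i)$, and the position in the inserted word. Its diffusivity is $p_1$ times that of $\tilde\eta$.

Seen from a tagged $1$-slot, $T_\ell$ acts as $(\zeta,\tilde\eta)\mapsto(\zeta,T_{\ell-1}\tilde\eta)$, by~\eqref{eq:linear} and~\eqref{eq:intertwine}. So it preserves the Palm law. For a shift-covariant map that moves the points of a stationary set by a covariant bijection, invariance of the Palm law seen from a tagged point is equivalent to invariance of the stationary law~\cite{Harris}, \cite[\S5]{FNRW}. Hence the law of $\eta$ is invariant under every $T_\ell$, and under $\Phi$ by Theorem~\ref{thm:invariant}. Starting from fair coins and iterating, one can prescribe any bounded i.i.d.\ laws for finitely many components.
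\end{example}

\section{The Brownian limit}
\label{sec:brownian}

Here we prove Theorem~\ref{thm:brownian}. We use the following uniform version of Proposition~\ref{prop:hmm}, proved in \S\ref{sec:postponed}.

\begin{proposition}
\label{prop:uniform}
For a critical hidden Markov chain, the probability that~\eqref{eq:scaled} holds with $\vep=\frac14$ tends to $1$ as $A\to\infty$, uniformly over integers $m\ge1$.
\end{proposition}

On a bounded interval, the Skorokhod map on $[0,\ell]$ is Lipschitz for the uniform norm~\cite{KLRS}. As in Lemma~\ref{lem:carrier}, its solutions forget the initial load after the path makes an increment larger than $\ell$. Together with scaling, this shows that $W_\ell$ and $U_\ell\xi$ are well defined, and jointly continuous in $(\ell,\xi)$ for locally uniform convergence.

Write $\ell_m=\lfloor\ell m\rfloor$. Then
\[
\xi^m[U_{\ell_m}\eta]=U_{\ell_m/m}\,\xi^m[\eta],
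\]
and $\xi^m[\eta]$ converges in law to $B$ by the invariance principle for finite Markov chains. Applying this to fair coins, Lemmas~\ref{lem:carrier}(c) and~\ref{lem:burke} pass to the limit. Thus $U_\ell$ preserves the law of $B$, and it is inverted by reflecting from right to left. The successive loads at a given point are i.i.d.\ uniform on $[0,\ell]$, and independent of the initial increments to its right. In particular,
\begin{equation}
\label{eq:touch}
\PP\big(W_\ell\text{ touches }\{0,\ell\}\text{ in }[-h,h]\big)\le\frac1\ell\,\EE\Big(\max_{[-h,h]}B-\min_{[-h,h]}B\Big)\le\frac{C\sqrt h}{\ell}.
\end{equation}

\begin{lemma}
\label{lem:sandwich}
Let $\eta$ be a critical hidden Markov chain, and let $h>0$. If $n=n(\ell)$ satisfies $n/\ell\to t$, then
\[
\lim_{\ell\to\infty}\limsup_{m\to\infty}\PP\Big(\xi^m[\Phi_{t/m}\eta]\ne\xi^m[U^n_{\ell_m}\eta]\text{ somewhere on }[-h,h]\Big)=0.
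\]
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$. Choose $A$ such that~\eqref{eq:scaled} holds with probability at least $1-\delta$ for every $m$, and work on this event. Put $n_\pm=\lfloor(t\pm\delta)\ell\rfloor$, so that $n_-\le n\le n_+$ for large $\ell$. Let $u^\pm$ be the fluxes from $\eta$ to $U_{\ell_m}^{n_\pm}\eta$, and $u$ the flux to $\Phi_{t/m}\eta$.

Take $k=\ell_m-1$ and $|x|\le hm^2/D+1$. Apply Proposition~\ref{prop:clock}(b) to $u^\pm$, and part (a) with $K\to\infty$ to $u$. This gives
\[
m\,\tau^\pm_k(x)=t\pm\delta+O(\ell^{-\beta}),\qquad m\,\tau_k(x)=t+O(\ell^{-\beta}),
\]
uniformly in $m$ and $x$. So $\tau_k^-(x)<\tau_k(x)<\tau_k^+(x)$ for large $\ell$.

The three configurations have the same $Z_j$ for $j<\ell_m$. By Lemma~\ref{lem:compare}(c), the differences of their fluxes are monotone up to level $\ell_m$. These differences then have the sign of their Wronskians, so
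\[
u_1^-(x)\le u_1(x)\le u_1^+(x).
\]
Suppose that the carrier is not blocked in the window during the steps from $n_-$ to $n_+$. Then these three fluxes coincide there with the flux after $n$ steps. By~\eqref{eq:sign}, $\Phi_{t/m}\eta=U^n_{\ell_m}\eta$ in the window.

It remains to bound the probability of blocking. The event that the continuous carrier avoids $\{0,\ell\}$ on $[-h-1,h+1]$ during these steps is open in $(\ell,\xi)$. By~\eqref{eq:touch}, its probability for $B$ is at least $1-C(\delta+1/\ell)$. So the limit superior in the statement is at most $\delta+C(\delta+1/\ell)$ for large $\ell$. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brownian}]
Let $\ell,\ell'\to\infty$, with $n/\ell\to t$ and $n'/\ell'\to t$. Equality of two paths on $[-h,h]$ is a closed condition. So Lemma~\ref{lem:sandwich} for fair coins and the invariance principle give
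\[
\PP\big(U^n_\ell B=U^{n'}_{\ell'}B\text{ on }[-h,h]\big)\longrightarrow1.
\]
By the Borel--Cantelli lemma, a suitable subsequence is almost surely eventually constant on each bounded interval. Its limit $\Pi_tB$ satisfies (a).

Each $\Pi_t$ preserves the law of $B$, being a limit in probability of maps that do. Composition of measure-preserving maps is continuous for convergence in probability. Hence $\Pi_s\Pi_t=\Pi_{s+t}$, and clearly $\Pi_0=\mathrm{id}$.

Part (b) follows from (a) and the identity $U_\ell S_c=S_cU_{c\ell}$.

For (d), fix times $t_1,\dots,t_p$. For fixed $\ell$, the paths $\xi^m[U_{\ell_m}^{\lfloor t_i\ell\rfloor}\eta]$ converge jointly in law to $U_\ell^{\lfloor t_i\ell\rfloor}B$ as $m\to\infty$. Now let $\ell\to\infty$, using (a) and Lemma~\ref{lem:sandwich}.

For (c), suppose that the current path has oscillation less than $\ell/2$ on $[0,h]$. With incoming load $w$, a step of $U_\ell$ acts on this window as $Q_{-w}$ if $w\le\ell/2$, and as $Q_{\ell-w}$ otherwise. So it applies $Q_a$ with $a$ uniform on $[-\ell/2,\ell/2]$, independently of the past of the window. By stationarity and Gaussian tails, the bound on the oscillation holds during the first $t\ell$ steps with probability tending to $1$.

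Until this bound fails, the sequence of jumps is that of the process in (c). The holding times are geometric, and after division by $\ell$ they converge to the required exponential times. By~\eqref{eq:touch}, the mean number of jumps in $t\ell$ steps is bounded in $\ell$. So the limiting process does not explode, and the finite-dimensional distributions converge. Together with (a) and stationarity, this proves (c).
\end{proof}

\section{Postponed proofs}
\label{sec:postponed}

\begin{proof}[Proof of Lemma~\ref{lem:carrier}]
(a) The recursion~\eqref{eq:carrier} preserves the order of two solutions. Their difference drops by one at each site where exactly one of them is blocked, and is otherwise unchanged. This gives the bound on the numbers of blocked sites. If the walk rises by $\ell$ over an interval, the lower solution reaches $\ell$ in that interval, and the two solutions meet. The case where the walk falls is symmetric. For $\eta\in\cY$ there are such intervals arbitrarily far to the left, which gives existence and uniqueness.

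(b) The function $\xi-W$ changes by $\sigma(x)$ at blocked sites and is constant elsewhere. So $\xi$ is bounded on any half-line with finitely many blocked sites. Conversely, suppose that $\xi$ is bounded on a half-line, and take $\ell$ larger than its oscillation there. Between consecutive blocked sites with opposite values of $\sigma$ the walk moves by $\ell+1$. So all blocked sites in the half-line have the same value of $\sigma$. Since $\xi-W$ is bounded, there are finitely many of them.

(c) If the carrier is blocked, the local rule fixes the pair. Otherwise it transfers a ball, and a second application transfers the ball back. So $W$, read backwards, is a right-to-left carrier for $T_\ell\eta$ that produces $\eta$. The walk of $T_\ell\eta$ is $\xi-2W$ up to a constant, so $T_\ell\eta\in\cY$. Bijectivity follows from (a) and its mirror image. Finally, $\ell-W$ is the carrier of $1-\eta$.
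\end{proof}

\begin{proof}[Proof of Propositions~\ref{prop:hmm} and~\ref{prop:uniform}]
The first proposition follows from the case $m=1$ of the second. Constants in this proof depend only on the chain.

Since $\sigma$ has mean zero, Poisson's equation provides a function $g$ on the state space such that
\[
M(x):=\sigma(x)+g(X_x)-g(X_{x-1})
\]
are martingale differences. Then $\EE M(0)^2=D>0$. By the central limit theorem and ergodicity, $\eta\in\cY$ almost surely.

Let $b$ be the indicator of the $k$-slots, and put $V(x):=W_k(x)-k/2+g(X_x)$. This process is adapted and of order $O(k)$, and its increments are $M(x)-\sigma(x)b(x)$. At a $k$-slot we have $\sigma(x)V(x-1)=k/2+O(1)$. Hence
\[
V(x)^2-V(x-1)^2=2V(x-1)M(x)+M(x)^2-(k+O(1))\,b(x).
\]
By Poisson's equation again, the partial sums of $M(x)^2-D$ are within $O(1)$ of those of a sequence of bounded martingale differences. Summing the last display between $0$ and $y$, we obtain
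\begin{equation}
\label{eq:mart}
kN_k(y)-Dy=\Sigma_k(y)+O\big(k^2+|N_k(y)|\big),
\end{equation}
where $\pm\Sigma_k(y)$ is a sum of $|y|$ martingale differences bounded by $Ck$.

Consider the grid $k=jm$, $y=im^2$, with $j\ge1$ and $i\in\Z$. Put $z=|y|/k^2=|i|/j^2$, so that $k^3/m+|y|=k^2(j+z)$. Azuma's inequality gives
\[
\PP\Big(|\Sigma_k(y)|>A'j^{-1/4}\big(k^3/m+|y|\big)\Big)\le2\exp\big(-cA'^2(j+z)^{1/2}\big).
\]
The sum of the right-hand side over $i$ and $j$ does not depend on $m$, and it tends to zero as $A'\to\infty$.

Suppose that none of these events occurs. In~\eqref{eq:mart} we have $k^2\le j^{-1/4}k^3/m$. For $k$ larger than a constant, the term $O(|N_k(y)|)$ can be absorbed in the left-hand side, with a relative error $O(1/k)$. For the other values of $k$, the index $j$ is bounded and we use $|N_k(y)|\le|y|$. So~\eqref{eq:scaled} holds on the grid, with $\vep=\frac14$ and $A=C(1+A')$.

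Finally, $N_k(y)$ is monotone in $y$, and $|N_k(y)|$ is monotone in $k$. Moving to neighbouring grid points changes $Dy/k$ by $O\big(m^2/k+|y|/(jk)\big)$, which is within the error allowed in~\eqref{eq:scaled}. So the bound extends to all $k\ge m$ and all $y$, with a larger constant $C$.
\end{proof}

\end{document}
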